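\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\est}{e_{\mathrm{st}}}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{remark}[thm]{REMARK}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\numberwithin{equation}{section}

\begin{document}
\title[Generic regularity of the heat flow]{Generic regularity of the harmonic map heat flow from a surface below the energy of stable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the finite-time singularities of the two-dimensional harmonic map heat flow survive small perturbations. Using jet transversality, real-analytic geometry and ideas from control theory, we prove the following for generic metrics on a closed surface and on a closed target of dimension at least four: a generic initial map with less energy than every stable harmonic sphere has a smooth flow for all time. For a generic target of positive isotropic curvature, this gives global regularity for generic data of arbitrary energy. The equation carries no force, and nothing is assumed about symmetry or about the bubble tree.
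\end{abstract}
\subjclass[2020]{53E99, 58E20, 35B44, 35K58}
\thanks{\textit{Keywords.} harmonic map heat flow, generic regularity, stable harmonic spheres, positive isotropic curvature.}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The harmonic map heat flow is the basic tool for deforming a map between Riemannian manifolds into a harmonic one. It also models the relaxation of liquid crystals and ferromagnets. Let $(M,g)$ be a closed surface and $(N,h)$ a closed manifold of dimension $n$. The flow is
\begin{equation}\label{flow}
u_t=\tau(u),\qquad u(\cdot,0)=u_0\in C^\infty(M,N),
\end{equation}
where the tension field $\tau(u)$ is minus the $L^2$-gradient of the energy $E(u)=\frac12\int_M|\nabla u|^2$. We denote by $T=T(g,h,u_0)\in(0,\infty]$ the lifespan of the smooth solution.

Eells and Sampson \cite{ES} proved that $T=\infty$ when $h$ has nonpositive curvature. For general targets, Struwe \cite{St} showed that a harmonic sphere bubbles off at every singularity. Thus $T=\infty$ whenever $E(u_0)$ is below the energy of every nonconstant harmonic sphere. Above this threshold singularities do occur, as Chang, Ding and Ye \cite{CDY} discovered for corotational maps into $\mathbb S^2$.

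This raises the question of \emph{whether blow-up persists under perturbation, or whether a generic flow is smooth}. For the target $\mathbb S^2$, Rapha\"el and Schweyer \cite{RS} constructed a blow-up regime that is stable among corotational maps. Its instability outside this class was conjectured in \cite{MRR,RS}, and van den Berg and Williams \cite{BW} gave formal and numerical evidence that blow-up is non-generic. D\'avila, del Pino and Wei \cite{DPW} constructed a codimension-one family of singular solutions. We also refer to \cite{Ho} for the corresponding question with noise, and to \cite{X} for the prevention of corotational blow-up by boundary control. On the other hand, Zhang \cite{Z} exhibits a target for which an open set of initial maps blows up, so the answer depends on the geometry of $N$.

For mean curvature flow, the principle that unstable singularity models can be perturbed away has been very successful \cite{CM,CCMS}. For \eqref{flow} the difficulty is that a singularity need not have a single model. Bubbles may live at several scales, and may depend on the sequence of times along which they are extracted \cite{To}. The recent structure theorems concern the target $\mathbb S^2$ \cite{JLS}, isolated bubbles \cite{RWW}, or almost-holomorphic maps \cite{HLS}. We are not aware of any generic regularity theorem for \eqref{flow} that allows arbitrary bubble trees. In this paper we prove one, for generic metrics and $n\ge4$.

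\subsection{The main results}

All spaces of metrics and maps carry the $C^\infty$ topology.

\subsubsection{\textbf{Generic initial maps}}
For a map $u$ from a surface to $N$, the Jacobi operator is
\[
L_uW=\nabla^*\nabla W-\sum_{i=1}^2R^h(W,\nabla_iu)\nabla_iu .
\]

\begin{defn}
A harmonic map $\omega:\mathbb S^2\to(N,h)$ is \emph{stable} if $L_\omega\ge0$. We denote by $\est(h)$ the infimum of the energies of the nonconstant stable harmonic spheres, with $\est(h)=\infty$ if there are none.
\end{defn}

Our first result says that, generically, unstable spheres can be dropped from Struwe's threshold.

\begin{thm}[Generic regularity]\label{thm:data}
Let $n\ge4$. There is a residual set of pairs $(g,h)$ with the following property. For every $T_0>0$, the initial maps with $T(g,h,u_0)>T_0$ form an open and dense subset of
\[
\{u_0\in C^\infty(M,N):E(u_0)<\est(h)\}.
\]
In particular, $T=\infty$ on a residual subset of this set.
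\end{thm}

\subsubsection{\textbf{Positively curved targets}}
Micallef and Moore \cite{MM} proved that, if $n\ge4$ and $h$ has positive isotropic curvature, every nonconstant harmonic sphere has index at least $(n-3)/2$. Hence $\est(h)=\infty$. This curvature condition is open, and it holds for strictly quarter-pinched metrics. We obtain a generic counterpart, in positive curvature, of the global existence theorem of Eells and Sampson.

\begin{cor}[Arbitrary energy]\label{cor:pic}
Let $n\ge4$. For a generic pair $(g,h)$ such that $h$ has positive isotropic curvature, the solution of \eqref{flow} is smooth on $M\times[0,\infty)$ for a residual set of $u_0\in C^\infty(M,N)$.
\end{cor}

\subsubsection{\textbf{A prescribed initial map}}
Theorem \ref{thm:data} follows from a statement in which the initial map is not perturbed at all.

\begin{thm}[Removal of singularities by a change of metrics]\label{thm:metric}
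Let $n\ge4$, $u_0\in C^\infty(M,N)$ and $T_0>0$. The set
\[
\mathcal P(u_0)=\{(g,h):E(u_0)<\est(h)\}
\]
is open, and the pairs with $T(g,h,u_0)>T_0$ form an open and dense subset of it.
\end{thm}

\begin{remark}
As in Smale's theorem on minimizing hypersurfaces \cite{Sm}, the metrics are generic. They do not depend on time, so every perturbed solution is a genuine harmonic map heat flow. Our results do not cover a prescribed target such as a round sphere, and they do not exclude bubbling at infinite time.
\end{remark}

\subsection{The strategy for the proof of Theorem \ref{thm:metric}}

Suppose that blow-up occurs on an open set of metrics. We show that an arbitrarily small change of $h$ lowers the energy left at the blow-up time by a fixed amount. This is impossible where that energy is almost minimal.

\begin{itemize}
\item[Step 1.] \emph{Make the track rigid.} For a dense set of analytic metrics, a piece of the three-dimensional track $u(M\times[0,T))\subset N$ determines its parametrization up to a time translation.

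\item[Step 2.] \emph{Find a slow bubble.} The total dissipation is finite. Hence, for some large $R$, a bubble of size $1/R$ stays almost still for a time much longer than $R^{-2}\log R$.

\item[Step 3.] \emph{Find an unvisited ball.} We find a ball in $N$, of radius polynomial in $1/R$, that the track first enters on this bubble. This is a quantitative form of the injectivity arguments of Floer theory \cite{FHS}. A change of $h$ inside the ball does not affect the earlier flow, and acts as an impulse on the bubble. If the track returns to the ball, it receives the same impulse again.

\item[Step 4.] \emph{Let the impulse grow.} The repeated impulses cannot cancel, and the slow bubble amplifies them until a definite amount of energy is lost. Crossing a critical energy level by means of a localized force is a technique of control theory, used in \cite{CX} for the flow from a circle. The growth is followed with a Dirichlet quotient, as in \cite{AN}.
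\end{itemize}

\subsection{The organization of the paper}
Section \ref{sec:prel} collects preliminary facts. Step 1 is carried out in Section \ref{sec:rigid}, and Steps 2 and 3 in Section \ref{sec:impulse}. Section \ref{sec:growth} contains Step 4 and the proofs of the theorems.

\subsection{Some further questions}
\begin{itemize}
\item Does Corollary \ref{cor:pic} hold for the round sphere $\mathbb S^n$, $n\ge3$? Step 1 fails there, because a track can stay inside a totally geodesic two-sphere.
\item Does Theorem \ref{thm:data} hold for $n=3$, where the track has codimension zero?
\item Is bubbling at infinite time also non-generic below $\est(h)$?
\end{itemize}

\section{Preliminary part}\label{sec:prel}

By Whitney's theorem we regard $M$ and $N$ as real-analytic submanifolds of some $\R^{\bar n}$. These embeddings are fixed and are not isometric. Differences, integrals and coordinate derivatives of maps are taken in $\R^{\bar n}$. We write $\|\cdot\|$ for the $L^2$ norm in space.

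\subsection{Some basic properties of the flow}
The following facts are classical; see \cite{St,LW,SU}.

\smallskip\noindent\textbf{(F1)} One has $\frac{d}{dt}E(u)=-\|u_t\|^2$. We call $\int\|u_t\|^2dt$ over an interval the \emph{dissipation} on it. The lifespan is lower semicontinuous in $(g,h,u_0)$, and the solution depends continuously on these data on compact subintervals of $[0,T)$. If $T<\infty$, then $\|\nabla u\|_{L^\infty}$ is unbounded. By the Bochner formula, this norm needs a time at least $cr^{-2}$ to grow from $r\ge1$ to $2r$.

\smallskip\noindent\textbf{(F2)} \emph{Rescaling by $R\ge1$} means replacing $g$ by $R^2g$ and $t$ by $R^2t$. It preserves the equation, the energy and the dissipation, and the rescaled surfaces have uniformly bounded geometry. As long as the rescaled solution satisfies $|\nabla u|\le2$, all its derivatives are bounded independently of $R$. Since $(\nabla_t+L_u)u_t=0$, we then also have
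\begin{equation}\label{ut}
\|u_t(t)\|_{C^k}\le C_k\|u_t\|_{L^2(M\times[t-1,t])}.
\end{equation}

\smallskip\noindent\textbf{(F3)} A \emph{bubble} is a nonconstant harmonic map $\omega:\R^2\to N$ of finite energy. It extends to a harmonic sphere. Hence it is a conformal minimal immersion away from finitely many branch points, and $|\nabla\omega|\to0$ at infinity. It is analytic if $h$ is.

\begin{lem}[Uniform instability]\label{lem:mu}
Let $\Lambda<\est(h_0)$. There are $\mu_0>0$ and a neighborhood $\mathcal V$ of $h_0$ with the following property. If $h\in\mathcal V$ and $\omega$ is a bubble in $(N,h)$ with $E(\omega)\le\Lambda$ and $\sup|\nabla\omega|=|\nabla\omega(0)|=1$, then $\langle L_\omega W,W\rangle<-\mu_0\|W\|^2$ for some compactly supported $W$.
\end{lem}

\begin{proof}
Otherwise there are $h_i\to h_0$ and such bubbles $\omega_i$ with $L_{\omega_i}\ge-1/i$. A subsequence converges locally smoothly to a bubble in $(N,h_0)$ of energy at most $\Lambda$, whose second variation is nonnegative on compactly supported fields. The second variation is conformally invariant and a point has zero capacity. So this bubble is a stable sphere, a contradiction.
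\end{proof}

Every bubble can be normalized in this way, so $\est\ge\Lambda$ on $\mathcal V$. Thus $\est$ is lower semicontinuous. We take $\mathcal V$ inside a small $C^{10}$ ball. We write $C_*$ for constants that depend only on $\mathcal V$ and $\mu_0$, provided the rescaling factor is large.

\subsection{Two quantitative lemmas}
The first lemma turns exact statements about jets into polynomial estimates. For globally subanalytic sets and functions we refer to \cite{DM}.

\begin{lem}[\L ojasiewicz inequality]\label{lem:loj}
Let $F,G\ge0$ be continuous globally subanalytic functions on a closed subset of a Euclidean space, and assume that $F=0$ implies $G=0$. There is $C$ such that, for all large $r$,
\[
|\xi|\le r\ \text{ and }\ F(\xi)\le r^{-C}\quad\Longrightarrow\quad G(\xi)\le1/r .
\]
\end{lem}

\begin{proof}
The function $r\mapsto\min(1,\inf\{F(\xi):|\xi|\le r,\ G(\xi)\ge1/r\})$ is positive by compactness, and it is globally subanalytic. Such a function exceeds a power of $r$ for large $r$ \cite{DM}.
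\end{proof}

The second lemma, of Remez type, says that at most points a function controls its own derivatives.

\begin{lem}\label{lem:remez}
Let $Q\subset\R^3$ be a cube of side $\varrho$. Let $f$ be a smooth vector-valued function on $2Q$ with $|\partial^\alpha f|\le C_\alpha\varrho^{-|\alpha|}$ for all $\alpha$. Let $\gamma,k\in\mathbb N$, and let $R$ be an integer that is large in terms of $k$, the $C_\alpha$ and the number of components. Then every $p\in Q$ outside a set of measure $R^{-\gamma}|Q|$ satisfies
\[
|\partial^\alpha f(q)|\le R\,(R^{\gamma+2}/\varrho)^{|\alpha|}\big(|f(p)|+R^{-k}\big)
\quad\text{for }|\alpha|\le k,\ |q-p|\le\varrho R^{-\gamma-2}.
\]
\end{lem}

\begin{proof}
We may assume that $\varrho=1$ and argue componentwise. Put $\lambda=R^{\gamma+2}$ and cut $Q$ into cubes of side $1/R$. On the triple of each of them, $f$ is within $R^{-k}$ in $C^k$ of a polynomial $P$ of degree $2k$.

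On a line parallel to the $i$-th axis, $|\partial_iP|>\lambda|P|$ can hold only within distance $2k/\lambda$ of a complex root. So it holds on a fraction at most $8k^2R/\lambda$ of the small cube. Apply this to all derivatives of $P$. Outside a fraction $C_kR/\lambda$ of the cube we obtain $|\partial^\alpha P(p)|\le\lambda^{|\alpha|}|P(p)|$ for all $\alpha$. Taylor's formula then gives $|\partial^\alpha P(q)|\le e^3\lambda^{|\alpha|}|P(p)|$ for $|q-p|\le1/\lambda$.
\end{proof}

\section{Rigidity of the space-time track}\label{sec:rigid}

Let $U$ be a map into $N$ defined near $p=(x,t)\in M\times\R$. We call it a \emph{solution to order $J$} if the $J$-jet of $U_t-\tau(U)$ vanishes at $p$. We write $U_1,U_2$ for its spatial derivatives. The second fundamental form $A$ of a submanifold is viewed as a linear map from symmetric tangent $2$-tensors to the normal space, and its \emph{rank} is the rank of this map.

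\begin{prop}\label{prop:rigid}
Let $n\ge4$. There are an integer $J$ and a dense set of analytic pairs $(g,h)$, which we call \emph{rigid}, with the following properties.
\begin{itemize}
\item[(R1)] The second fundamental form of every bubble has rank two on a dense open set.
\item[(R2)] Let $U$ be a solution to order $J$ at $p$. Assume that $U(\cdot,t)$ is an immersion at $x$, with second fundamental form of rank at least two. If the $J$-jet of $U_t\wedge U_1\wedge U_2$ vanishes at $p$, then $U_t(p)=0$.
\item[(R3)] Let $U,U'$ be solutions to order $J$ at $p=(x,t)$ and $p'=(x',t')$, with $dU(p)$ injective. Let $\chi$ be a local diffeomorphism of $M\times\R$ sending $p$ to $p'$. If the $J$-jet of $U-U'\circ\chi$ vanishes at $p$, then $x=x'$ and $d(t\circ\chi)=dt$ at $p$.
\end{itemize}
\end{prop}

\subsection{Generic jets of metrics}
We use Thom's transversality argument in the following form. Let $\mathfrak B$ be a semialgebraic set of $J$-jets of metrics in dimension $q$, invariant under changes of coordinates and of codimension greater than $q$. Add to an analytic metric the restriction of a polynomial tensor of degree at most $2J+1$ on $\R^{\bar n}$. The $J$-jet at a point is a submersive function of the coefficients. By Sard's theorem, for almost all small coefficients the new metric has no jet in $\mathfrak B$.

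The same holds for a set of pairs of jets at distinct points, if its codimension is greater than $2q$. Hence a dense set of analytic metrics avoids any finite family of such sets. The sets used below are semialgebraic by the Tarski--Seidenberg theorem.

\begin{lem}\label{lem:g}
For $J_0$ large, a dense set of analytic metrics $g$ has the following properties at every $x\in M$.
\begin{itemize}
\item[(G1)] There is no vector field $X$ with $X(x)\ne0$ such that the Lie derivative $\mathcal L_Xg$ has the same $J_0$-jet at $x$ as a constant multiple of $g$.
\item[(G2)] If $f$ is a local diffeomorphism, $c>0$, and $f^*g$ and $cg$ have the same $(J_0+1)$-jet at $x$, then $f(x)=x$ and $c=1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $d\sim J_0^2/2$ be the dimension of the space of polynomials of degree at most $J_0$ in two variables. The $J_0$-jets of metrics depend on $3d$ parameters.

If (G1) fails, then in coordinates with $X=\partial_1$ the jet of $g$ is that of $e^{cx_1}g_0(x_2)$. Counting the change of coordinates, such jets depend on $2d+o(d)$ parameters. Pairs of jets related by $f^*g=cg$ depend on $5d+o(d)$ parameters, out of $6d$. Both codimensions tend to infinity. So we may arrange (G1), as well as the conclusion $f(x)=x$ in (G2).

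In the situation of (G2), the Gauss curvature then satisfies $|\nabla^iK_g|^2(x)=c^{-i-2}|\nabla^iK_g|^2(x)$ for $i\le J_0-1$. If $c\ne1$, these derivatives vanish. Then $g$ is Euclidean to order $J_0+1$ in normal coordinates, which contradicts (G1).
\end{proof}

Put $S_U=g^{ij}U_i\otimes U_j$. If $U$ takes its values in a submanifold $Y$, the normal part of $\tau(U)$ is $A_Y(S_U)$. The tangential part is the tension field of $U$ as a map into $Y$.

\begin{lem}\label{lem:h}
Let $n\ge4$ and $J_1\in\mathbb N$. For $J$ large, a dense set of analytic metrics $h$ has the following properties.
\begin{itemize}
\item[(H1)] No piece of minimal surface has second fundamental form of rank at most one everywhere.
\item[(H2)] For any $g$, under the hypotheses of (R3), the $J_1$-jet of $S_U\wedge(S_{U'}\circ\chi)$ vanishes at $p$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Y$ be a germ of a submanifold of dimension $q\in\{2,3\}$, written as a graph over a coordinate plane. Let $d\sim J^q/q!$ be the dimension of the space of polynomials of degree at most $J$ in $q$ variables. Changing the order of a jet by a bounded amount, or adding jets of functions of fewer variables, changes a count of parameters by $o(d)$. The jet of $Y$ depends on $(n-q)d+o(d)$ parameters.

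Straighten $Y$, and use indices $a,b\le q<\alpha,\beta$. Call the Taylor coefficients of $\partial_\beta h_{ab}|_Y$ \emph{free}. The other coefficients of $h$ determine $h$ along $Y$. Once they are fixed, the jet of $A^\alpha_{ab}=\Gamma^\alpha_{ab}|_Y$ is an affine bijective function of the free coefficients, because the matrix $(h^{\alpha\beta})$ is invertible.

\emph{Proof of (H1).} Here $q=2$, and $A$ has $3(n-2)$ entries. Suppose that $Y$ is minimal and that $A$ has rank at most one. By minimality, $A$ is determined by the $2\times(n-2)$ matrix $(A^\alpha_{11},A^\alpha_{12})$. Either this matrix vanishes identically, or some entry is nonzero at some point. Near such a point the matrix is determined by the row and the column of that entry, that is, by $n-1$ functions. The corresponding jets of $h$ have codimension at least
\[
3(n-2)d-(n-1)d-(n-2)d-o(d)=(n-3)d-o(d).
\]

\emph{Proof of (H2).} Here $q=3$ and $Y$ is the image of $U$. The $J$-jets of $U$ and $U'$ take values in $Y$, and solve the heat flow into the induced metric. This equation can be solved for $\partial_1^2U$. Hence, given $h$ along $Y$, the two jets are determined by the jets of $g$ at $x$ and $x'$ and by Cauchy data on $\{x_1=0\}$. These are $o(d)$ parameters.

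Fix them, and regard $S_U,S_{U'}$ as tensors on $Y$. The normal parts of the equations are $A(S_U)=A(S_{U'})=0$, up to order $J-2$. If (H2) fails, some $2\times2$ minor $\Delta$ of the pair $(S_U,S_{U'})$ vanishes to order at most $J_1$. By Cramer's rule, the image of $A\mapsto(A(S_U),A(S_{U'}))$ contains all multiples of $\Delta$. So we have at least $2(n-3)d-o(d)$ independent affine conditions on the free coefficients. Subtracting the parameters of $Y$, the codimension is again at least $(n-3)d-o(d)$.

In both cases the codimension exceeds $n$ for large $J$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
Take $g$ as in Lemma \ref{lem:g}. Take $h$ and $J\ge J_1$ as in Lemma \ref{lem:h}, with $J_1=J_0+10$. Below, $\approx$ denotes equality of Taylor expansions at the base point. Each argument starts from order at least $J_1$ and loses fewer than nine orders.

Property (R1) follows from (H1) and the analyticity of bubbles.

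\emph{Proof of (R3).} By (H2), $S_U\approx\rho\,S_{U'}\circ\chi$ for a positive function $\rho$. Since $dU'$ is injective, $\chi$ pushes the spatial tensor $g^{-1}$ forward to $\rho g^{-1}$, to the same order. Write $\chi=(f,s)$ with $f\in M$ and $s\in\R$. The spatial block of this identity gives $f(\cdot,t)^*g\approx\rho g$. The mixed block then gives $d_xs\approx0$. By conformal invariance,
\[
s_t\,U'_t\circ\chi+d_xU'(f_t)\approx U_t\approx\tau(U)\approx\rho\,\tau(U')\circ\chi\approx\rho\,U'_t\circ\chi .
\]
Injectivity of $dU'$ gives $s_t\approx\rho$, and therefore $d_x\rho\approx0$. Now (G2) yields $x'=x$ and $\rho(p)=1$. Hence $ds=dt$ at $p$.

\emph{Proof of (R2).} Assume that $t=0$ at $p$ and that $U_t(p)\ne0$. By hypothesis $U_t\approx d_xU(X)$ for a time-dependent vector field $X$. The field $X_0=X(\cdot,0)$ does not vanish at $x$. Let $V=U(\cdot,0)$, and let $f$ solve $f_t=d_xf(X)$ with $f(\cdot,0)=\mathrm{id}$. Then $U\approx V\circ f$.

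The normal part of the equation is $A(S_{V\circ f})\approx0$, where $A$ is the second fundamental form of the image of $V$. Two components of $A$ are independent, and symmetric $2$-tensors on a plane form a three-dimensional space. So $S_{V\circ f}$ is proportional to a time-independent tensor on this surface, which must be $S_V$. This means that $f(\cdot,t)^*g\approx\rho g$ for some function $\rho$. Hence $X(\cdot,t)$ is conformal up to the order considered, and $\rho_t\approx\operatorname{div}X_0$ at $t=0$.

We have $\tau(V)\approx dV(X_0)$ and $\tau(V\circ f)\approx\rho\,\tau(V)\circ f$. The equation therefore gives $X\approx\rho f^*X_0$. Differentiating at $t=0$,
\[
X_t(\cdot,0)\approx(\operatorname{div}X_0)X_0 .
\]
In an isothermal coordinate, $X_0$ and $X_t(\cdot,0)$ have holomorphic Taylor expansions. So does their quotient $\operatorname{div}X_0$. Being real, it has a constant Taylor expansion $c$. Thus $\mathcal L_{X_0}g\approx cg$, which contradicts (G1). \qed

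\section{Construction of a late impulse}\label{sec:impulse}

In this section and the next, $\Lambda,\mathcal V,\mu_0$ are as in Lemma \ref{lem:mu}. We write $\tau_h$ when the target metric varies.

\begin{prop}\label{prop:impulse}
Let $(g,h)$ be rigid, with $h\in\mathcal V$, $E(u_0)\le\Lambda$ and $T<\infty$. There is $\mu\ge\mu_0$ such that, for every large integer $m$, one can find
\begin{itemize}
\item a scale $R$, a point $x\in M$, a time $t_*<T$, and a unit vector $\nu\in T_{u(x,t_*)}N$,
\item a smooth symmetric $2$-tensor $b$ on $N$,
\item an integer $I\ge1$, and numbers $\ell>0$ and $K\ge\max(m,I)$,
\end{itemize}
with $R\to\infty$ and $t_*\to T$ as $m\to\infty$, and with the following properties. Here $u$ is rescaled by $R$, and the origin of time is moved to $t_*$.
\begin{itemize}
\item[(i)] One has $|\nabla u|\le2$ for $t\le\ell+2$. If $D$ is the dissipation on $[-2,\ell]$, then
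\[
\ell D\to0,\qquad I^2D\to0,\qquad \ell/\log K\to\infty .
\]
\item[(ii)] One has $L_{u(0)}\ge-\mu-o(1)$. There are fields $\varphi_m$, bounded in $L^2$, with $\|(L_{u(0)}+\mu)\varphi_m\|\to0$ and $\liminf|\langle\varphi_m(x),\nu\rangle|>0$.
\item[(iii)] One has $\|b\|_{C^m}\le K$. The set $u^{-1}(\operatorname{supp}b)\cap\{t\le\ell\}$ is covered by disjoint sets $\Omega_1,\dots,\Omega_I$, where $\Omega_i$ lies within distance $1/(mI)$ of $(x,s_i)$ and $0=s_1<\dots<s_I\le\ell+1$. For $0<\eps\le1/K$, the tensor $h+\eps b$ is a metric, and $F=\tau_{h+\eps b}(u)-\tau_h(u)$ satisfies
\[
\int_{\Omega_i}|F|\le2\eps,\qquad\Big|\int_{\Omega_i}F+\eps\nu\Big|\le\frac{\eps}{mI}.
\]
\end{itemize}
\end{prop}

The proof occupies the rest of this section.

\subsection{Part 1: a slow unstable bubble}
Let $t_j$ be the first time at which $\|\nabla u\|_{L^\infty}=2^j$. Fix a large integer $j_0$, and let $D_j$ be the dissipation on $[t_{j-j_0-1},t_{j+1}]$. Since $\sum D_j<\infty$, we may pass to a subsequence along which $jD_j\to0$. Choose $\ell=\ell_j$ with
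\begin{equation}\label{ell}
\ell/j\to\infty,\qquad \ell D_j\to0 .
\end{equation}
Rescale by $R=2^j$, keeping the names $t_i$ for the rescaled times. The set $\Omega=M\times[0,t_{j+1}]$ has volume $O(R^4)$, and all derivatives of $u$ are bounded on it.

By (F1), $t_{j-j_0}-t_{j-j_0-1}\ge3$ if $j_0$ is large. Moreover $t_{j+1}-t_j>\ell+3$ for large $j$. Otherwise \eqref{ut} would give $\|u(t_{j+1})-u(t_j)\|_{C^1}\le C\sqrt{\ell D_j}\to0$, whereas the gradient doubles. Also by \eqref{ut}, around any sequence of points of $M\times[t_{j-j_0},t_j]$ the flow subconverges to a static harmonic map on $\R^2$ of energy at most $\Lambda$.

Let $-\mu_j$ be the minimum, over $t\in[t_{j-j_0},t_j]$, of the lowest eigenvalue of $L_{u(t)}$. Apply Lemma \ref{lem:mu} to a limit centered at maxima of $|\nabla u(t_j)|$. This gives $\mu_0\le\mu_j\le C_*$ for large $j$, and we may assume $\mu_j\to\mu$.

Let the minimum be attained at time $\sigma_j$. Normalize an eigenfunction so that its length has maximum $1$, attained at $x_j$. The maximum principle gives $|\nabla u(x_j,\sigma_j)|\ge c_0$, where $c_0>0$ depends only on $\mu_0$ and $h$. We require $2^{-j_0}<c_0/4$. Along a subsequence we obtain a bubble $\omega$ and a bounded analytic field $\varphi\ne0$ with $L_\omega\varphi=-\mu\varphi$. Outside a compact set $\Delta|\varphi|\ge\frac\mu2|\varphi|$, so $\varphi$ decays exponentially.

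The field $\varphi$ is not everywhere tangent to $\omega$. Indeed, if it were, cutting it off near infinity and near the branch points would give a compactly supported field $d\omega(X)$ of negative second variation. But $\omega$ is conformal, so reparametrizations cannot decrease its energy.

By analyticity and (R1), after moving $x_j$ slightly we may assume the following at the origin: $|\nabla\omega|>c_0/2$, the second fundamental form of $\omega$ has rank two, and $\varphi$ has a nonzero normal component. Choose a basis $\nu_1,\dots,\nu_{n-2}$ of unit normal vectors there, with $\langle\nu_i,\varphi(0)\rangle\ne0$ for every $i$.

\subsection{Part 2: points of first passage}
Fix a large $m$. Until the end of Part 4 we let $j\to\infty$, and the constants may depend on $m$. In normal coordinates at $x_j$, set
\[
G(x,t)=\sum_{|\alpha|\le m}|\partial_x^\alpha u(x,t)-\partial^\alpha\omega(0)|^2 .
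\]
There is a disc $\mathbb D$ about the origin, independent of $j$ and of radius at most $1/m$, on which $G(\cdot,\sigma_j)<1/m$ for large $j$. On the other hand $G>2/m$ on $\mathbb D\times[0,t_{j-j_0}]$, since $|\nabla u|<c_0/4$ there.

For $(x,y)\in\mathbb D\times(1/m,2/m)$, let $t_*\in(t_{j-j_0},\sigma_j)$ be the \emph{first} time at which $G(x,\cdot)=y$, and put $p=(x,t_*)$. Let $I(x,y)$ be the number of $t\in[t_*,t_*+\ell+2]$ with $G(x,t)=y$. Let $D(x,y)$ be the dissipation on $[t_*-2,t_*+\ell]$. We say that a property holds for \emph{most} $(x,y)$ if it fails on a set whose measure tends to zero as $j\to\infty$.

\begin{lem}\label{lem:most}
Let $\mathcal E_j\subset\Omega$ have measure tending to zero. There is $C$ such that, for most $(x,y)$,
\[
p\notin\mathcal E_j,\quad |G_t(p)|\ge R^{-3},\quad I(x,y)^2D(x,y)\le\frac1m,\quad |u_t\wedge u_1\wedge u_2|(p)\ge R^{-C}.
\]
\end{lem}

\begin{proof}
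The first property holds because $G_t$ is bounded. For fixed $x$, the image of $\{|G_t|<R^{-3}\}$ under $G(x,\cdot)$ has measure $O(R^{-3}R^2)$. This gives the second.

For the third, cut $[t_{j-j_0},t_j]$ into intervals $H$ of length $\ell$, the last one possibly shorter. Let $D_H$ be the dissipation on $H+[-2,\ell+2]$, so that $\sum D_H\le CD_j$. By \eqref{ut}, the total variation of $G(x,\cdot)$ on $H+[0,\ell+2]$ is at most $C\sqrt{\ell D_H}$. The total variation is the integral over $y$ of the number of preimages. Therefore
\[
\int I(x,y)\sqrt{D(x,y)}\,dy\le C\sum_H\sqrt{\ell D_H}\sqrt{D_H}\le C\sqrt\ell\,D_j\to0 .
\]

For the fourth, put $\Theta=u_t\wedge u_1\wedge u_2$. Cover $\mathbb D\times[t_{j-j_0},t_j]$ by $O(R^2)$ unit cubes. Apply Lemma \ref{lem:remez} to $u_t$ and to $\Theta$, with $\gamma=3$ and $k$ large. By the first property, most $p$ avoid the exceptional sets. By the second, some derivative of $u_t$ of order at most $m$ has size at least $cR^{-3}$ at $p$. Hence $|u_t(p)|\ge R^{-C}$.

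The spatial $2$-jet of $u$ at $p$ is close to that of $\omega$ at the origin. So the two rank conditions in (R2) hold with uniform bounds. We apply Lemma \ref{lem:loj} to (R2), in finitely many compact analytic charts and in the original scale. The variables are the base point, the $(J+2)$-jet of a solution to order $J$, and the reciprocals of the sums of squared minors that express the two rank conditions. They range over a closed globally subanalytic set, and for $u$ at $p$ they are bounded by a power of $R$. We conclude that some derivative of $\Theta$ of order at most $J$ has size at least $R^{-C}$ at $p$. Lemma \ref{lem:remez} then gives $|\Theta(p)|\ge R^{-C}$. None of these exponents depends on $k$, so $k$ can be chosen last.
\end{proof}

For $1\le i\le n-2$, choose a linear map $\pi_i:\R^{\bar n}\to\R^3$ whose components on $T_{\omega(0)}N$ are the $h$-inner products with $\partial_1\omega(0)$, $\partial_2\omega(0)$ and $\nu_i$. Consider the covectors
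\[
\lambda_i=\det(\pi_iu_1,\pi_iu_2,\pi_i\,\cdot\,)\quad\text{on }T_{u(p)}N .
\]
They annihilate $u_1$ and $u_2$. For large $m$ they are close to nonzero multiples of $\langle\nu_i,\cdot\rangle$, so they form a uniformly independent basis of this annihilator. Hence there is $C_0$ such that, for most $(x,y)$, one of the maps $\pi=\pi_i$ satisfies
\begin{equation}\label{jac}
|\det d(\pi\circ u)(p)|=|\lambda_i(u_t)|\ge R^{-C_0}.
\end{equation}

\subsection{Part 3: the sheets of the track}
Let $\pi$ be one of these maps, and let $\Phi=\pi\circ u:\Omega\to\R^3$.

\begin{lem}\label{lem:sheets}
There is $C_1\ge1$ such that the following holds for every $k$. Let $p\in\Omega$ satisfy \eqref{jac} and lie outside a certain set of measure $o(1)$. Put $w=\Phi(p)$ and $B=B(w,R^{-C_1})$. Then $\Phi^{-1}(B)$ lies in the interior of $\Omega$. It is the disjoint union of at most $R^{C_1}$ open sheets $\chi_i(B)$, where
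\[
\Phi\circ\chi_i=\mathrm{id},\qquad\chi_1(w)=p,\qquad|\partial^\alpha\chi_i|\le C_\alpha R^{C_1|\alpha|}\quad(\alpha\ne0).
\]
Moreover, the differences $f_i=u\circ\chi_i-u\circ\chi_1$ satisfy
\begin{equation}\label{harnack}
\sup_B|\partial^\alpha f_i|\le R^{C_1(1+|\alpha|)}\big(|f_i(w)|+R^{-k}\big),\qquad|\alpha|\le k .
\end{equation}
\end{lem}

\begin{proof}
The preimages of a given value that satisfy \eqref{jac} are $cR^{-C_0}$-separated, so there are $O(R^{4+3C_0})$ of them. By the area formula, we may therefore discard any set of values $w$ of measure $O(R^{-\gamma})$, where $\gamma\ge4C_0+6$ is an integer.

Let $\varrho=R^{-3\gamma-12}$ and $\mathcal Z=\{|\det d\Phi|\le\varrho\}$. Cover $\Omega$ by $O(R^4\varrho^{-3})$ sets of diameter $\varrho$. If one of them meets $\mathcal Z$, then $d\Phi$ has a singular value at most $\varrho^{1/3}$ at one of its points. The $\varrho^2$-neighborhood of its image then has volume $O(\varrho^{10/3})$. Since $\partial\Omega$ has area $O(R^2)$, the $\varrho^2$-neighborhood of $\Phi(\mathcal Z\cup\partial\Omega)$ has measure $O(R^4\varrho^{1/3})=O(R^{-\gamma})$.

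Cover the bounded set $\pi(N)$ by a grid of cubes $Q$ of side $\varrho^2/10$. Discard those for which $3Q$ meets $\Phi(\mathcal Z\cup\partial\Omega)$. Over each remaining $3Q$, the map $\Phi$ is a proper local diffeomorphism, hence a trivial covering. Each sheet has volume at least $c\varrho^6$, so there are $O(R^4\varrho^{-6})$ sheets. The inverses satisfy $|\partial^\alpha\chi_i|\le C_\alpha\varrho^{-2|\alpha|}$.

Apply Lemma \ref{lem:remez} to all the differences $u\circ\chi_i-u\circ\chi_{i'}$. Choose its first exponent so large that the union of the exceptional sets has measure at most $R^{-\gamma}|Q|$. This choice does not depend on $k$, and \eqref{harnack} follows.
\end{proof}

Let $k$ be large, to be fixed in Part 4. Choose $(x,y)$ and $\pi$ so that Lemma \ref{lem:most}, \eqref{jac} and Lemma \ref{lem:sheets} all apply at $p$. From now on, exponents denoted by $C$ do not depend on $k$. We write $\zeta$ for a bound of the form $R^{-k'}$, where $k'\to\infty$ as $k\to\infty$. It may change from line to line.

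Call a sheet \emph{close} if $|f_i(w)|\le3R^{-k}$.

\begin{lem}[Close sheets are later copies]\label{lem:close}
For each close sheet there is $s_i\in\R$, with $s_1=0$, such that on a ball of radius $cR^{-C_1}$ about $p$,
\begin{equation}\label{copy}
\chi_i\circ\Phi(q)=q+(0,s_i)+O(\zeta),\qquad\|u(\cdot+(0,s_i))-u\|_{C^{m+1}}=O(\zeta).
\end{equation}
If $k$ is large, the $s_i$ are distinct and nonnegative, and at most $I(x,y)$ of them lie in $[0,\ell+1]$.
\end{lem}

\begin{proof}
Let $\chi=\chi_i\circ\Phi$ on $\chi_1(B)$. By \eqref{harnack}, the $J$-jet of $u\circ\chi-u=f_i\circ\Phi$ is $O(\zeta)$ at every point. We apply Lemma \ref{lem:loj} to (R3). The variables are now the two base points, the jets of $u$ at these points, the jet of $\chi$, and the reciprocals of $\det d\chi$ and of the Gram determinant of $du$. All are bounded by $R^C$.

It follows that the spatial components of $\chi(q)$ and $q$ differ by $O(\zeta)$, and that $d(t\circ\chi)=dt+O(\zeta)$. Integrating gives the first part of \eqref{copy}. The second part follows in $C^0$. It then follows in $C^{m+1}$ on a smaller ball, by interpolation with the bounded higher derivatives of $u$.

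Consequently $G(x,t_*+s_i)=y+O(\zeta)$ and $|G_t(x,t_*+s_i)|\ge R^{-3}/2$. Since $G_{tt}$ is bounded, $G(x,\cdot)$ takes the value $y$ at a time $t_*+s_i+O(\zeta)$. Each sheet contains a ball of radius $cR^{-C_1}$ about $\chi_i(w)$. Thus the $s_i$ are $cR^{-C_1}$-separated, and these times are distinct. The remaining assertions follow from the definitions of $t_*$ and $I(x,y)$.
\end{proof}

\subsection{Part 4: the perturbation of the metric}
Let $B'$ be the closed ball of center $w$ and radius $R^{-4C_1}$. By \eqref{harnack}, a sheet that is not close has $|f_i|>2R^{-k}$ on $B'$. For a close sheet, $|f_i|$ varies on $B'$ by $O(R^{-k-2C_1})$. There are at most $R^{C_1}$ sheets. Hence some interval $[r,r']\subset[R^{-k},2R^{-k}]$ of length $R^{-k-2C_1}$ is missed by all the functions $|f_i|$ on $B'$. Let $\beta$ be a cutoff, equal to $1$ on $[0,r]$ and to $0$ on $[r',\infty)$.

Let $\theta=t\circ\chi_1$ be the time function of the first sheet. Let $a\ge0$ be a multiple of a standard bump function on $B'$, normalized by
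\[
\int_{\chi_1(B')}(a\circ\Phi)\,|\nabla^h(\theta\circ\pi)|(u)=1 .
\]
Here $c\le|\nabla^h(\theta\circ\pi)|(u)\le R^C$, the lower bound coming from $d(\theta\circ\pi)(u_t)=1$. So $\pi^*(a\,d\theta^2)$ has $C^2$ norm at most $R^C$. For $z\in N$, define
\[
b(z)=\beta\big(|z-u\circ\chi_1(\pi z)|\big)\,\pi^*(a\,d\theta^2)(z),
\]
extended by zero. Its $C^m$ norm is bounded by a power of $R$ that depends on $k$ and $m$.

The track $u(\Omega)$ meets $\operatorname{supp}b$ only on those sheets for which $|f_i|<r$ on $B'$. These sheets are close, and $b=\pi^*(a\,d\theta^2)$ near them. Number those with $s_i\le\ell+1$ from $1$ to $I$, in increasing order of $s_i$, and put $\Omega_i=\chi_i(B')$. Then $I\le\min(I(x,y),R^{C_1})$, and $\Omega_i$ lies within $CR^{-3C_1}+O(\zeta)$ of $p+(0,s_i)$.

We now compute $F$. On the first sheet, replacing $h$ by $h+\eps b$ adds
\[
\frac\eps2\,a(\pi v)\,|\nabla(\theta\circ\pi\circ v)|^2
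\]
to the energy density of a map $v$ near $u$. Since $\theta\circ\pi\circ u=t$ has zero spatial gradient, this term has zero first variation at $u(t)$. Hence $(h+\eps b)(\tau_{h+\eps b}(u),\cdot)=h(\tau_h(u),\cdot)$. We have $\tau_h(u)=u_t$ and $b(u_t,\cdot)=(a\circ\Phi)\,d(\theta\circ\pi)$. Therefore
\[
F=-\eps\,(a\circ\Phi)\,\nabla^h(\theta\circ\pi)(u)+O(\eps^2R^C)\quad\text{on }\Omega_1 .
\]
Let $\nu$ be the direction of $\nabla^h(\theta\circ\pi)$ at $u(p)$. On $\Omega_1$ this direction varies by $O(R^{-2C_1})=o(1/I)$.

On all the sheets considered, $F$ is one and the same function of the spatial $1$-jet of $u$, with Lipschitz constant $\eps R^C$. By \eqref{copy}, its values on the $i$-th sheet are those on the first, translated by $s_i$, up to $O(\eps\zeta)$. Now fix $k$ so large that all the bounds $\zeta$ are at most $R^{-3C_1}$. Then let $K$ be a sufficiently large fixed power of $R$. This gives (iii) for large $j$.

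Finally, choose $j=j(m)$ so large that all the above holds, and that $\ell D_j\le1/m$ and $\ell\ge m\log K$. This is possible by \eqref{ell}, and together with Lemma \ref{lem:most} it gives (i).

The first assertion of (ii) follows from the definition of $\mu_j$. Since $G(p)\le2/m$, every limit of the flows centered at $p$ has the Taylor series of $\omega$ at the origin. By analyticity it equals $\omega$. We obtain $\varphi_m$ by transplanting $\varphi$, cut off on slowly growing balls. The covector $d(\theta\circ\pi)$ at $u(p)$ is a multiple of $\lambda_i$, so $\nu$ is $o(1)$-close to one of the vectors $\pm\nu_i$. This proves (ii), and Proposition \ref{prop:impulse} follows. \qed

\section{Growth of the impulse and loss of energy}\label{sec:growth}

We keep the setting and the rescaled variables of Proposition \ref{prop:impulse}. Put $\eps=\exp(-\sqrt{\ell\log K})$. As $m\to\infty$,
\begin{equation}\label{eps}
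\eps K^C\to0\ \text{ for every }C,\qquad\log(1/\eps)=o(\ell),\qquad\eps\ell\to0 .
\end{equation}
In particular $h+\eps b\to h$ in $C^\infty$. Let $v$ be the solution with data $(g,h+\eps b,u_0)$, rescaled like $u$. By (iii) and uniqueness, $v=u$ for $t\le-1$, and the two energies agree for these times.

\begin{prop}\label{prop:drop}
There is $\eta>0$, depending only on $\mathcal V$ and $\mu_0$, such that for large $m$ the energy of $v$ falls below $E(u(-1))-\eta$ while $v$ is still smooth.
\end{prop}

We first deduce the main results, and then prove this proposition.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
The openness statements follow from the lower semicontinuity of $\est$ and of $T$. Suppose that $T\le T_0$ on a nonempty open set $\mathcal U\subset\mathcal P(u_0)$. After shrinking $\mathcal U$, we may assume that $E(u_0)\le\Lambda$ and $h\in\mathcal V$ on $\mathcal U$, with $\Lambda,\mathcal V$ as in Lemma \ref{lem:mu}. Set
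\[
E_*(g,h)=\inf_{t<T}E(u(t))=\lim_{t\uparrow T}E(u(t)).
\]
By (F1), this function is upper semicontinuous. Proposition \ref{prop:rigid} therefore provides a rigid pair $(g,h)\in\mathcal U$ with $E_*(g,h)<\inf_{\mathcal U}E_*+\eta/2$.

Apply Propositions \ref{prop:impulse} and \ref{prop:drop} to this pair. For large $m$ we have $(g,h+\eps b)\in\mathcal U$. Since $t_*\to T$,
\[
E_*(g,h+\eps b)\le E_*(g,h)+o(1)-\eta<\inf_{\mathcal U}E_*,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:data}]
Let $\{u_0^i\}$ be a countable dense subset of $C^\infty(M,N)$. For all $i,k\in\mathbb N$, the set of $(g,h)\in\mathcal P(u_0^i)$ with $T(g,h,u_0^i)\le k$ is nowhere dense, by Theorem \ref{thm:metric}. Let $(g,h)$ lie outside the union of these sets. Then every $u_0^i$ with $E(u_0^i)<\est(h)$ has a global flow. This gives density, and openness follows from (F1).
\end{proof}

\subsection{The linear phase}
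Identify the bundles $u(t)^*TN$ by parallel transport in time, and write $L_t=L_{u(t)}$. Then $\partial_tL_t$ is a first-order operator whose coefficients are $O(e(t))$, where $e(t)=\|u_t(t)\|_{C^1}$. By \eqref{ut},
\begin{equation}\label{drift}
\int_{-1}^se(t)\,dt\le C\sqrt{(s+2)D},\qquad s\le\ell .
\end{equation}
Hence $L_t\ge-\mu-o(1)$ on $[-1,\ell]$. We use the Dirichlet quotient
\[
\mathcal Q_t(W)=\langle L_tW,W\rangle/\|W\|^2 .
\]
If $\mathcal Q_t(W)\le0$, then $\|W\|_{H^1}\le C_*\|W\|$. In that case a small perturbation $W'$ changes the quotient by $O(\|W'\|_{H^1}/\|W\|)$.

Let $W_i$ solve $(\partial_t+L_t)W_i=\mathbf 1_{\Omega_i}F$ with $W_i(-1)=0$. We have $|F|\le C\eps K$ and $\int_{\Omega_i}|F|\le2\eps$. Parabolic smoothing gives, for times up to $\ell$,
\begin{equation}\label{Wi}
\|W_i(t)\|_{C^1\cap H^1}\le C\eps K\ \text{ for }t\le s_i+1,\qquad\|W_i(s_i+1)\|_{H^1}\le C\eps .
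\end{equation}
We count each impulse only after it has been smoothed, and set $V(t)=\sum_{s_i+1\le t}W_i(t)$.

\begin{lem}[No cancellation]\label{lem:linear}
There is a time $t_0=O(\log K)$ such that $\|V(t_0)\|/(\eps I)\to\infty$ and $\mathcal Q_{t_0}(V(t_0))\le-\mu/3$.
\end{lem}

\begin{proof}
Put $\kappa=\mu/100$ and $d=\max(\sqrt D,1/(mI))$, so that $dI\to0$. Define $S$ by $e^{\mu S}=d^{-4}$. Then $S\to\infty$ and $S=O(\log K)=o(\ell)$. Let $\delta_\nu$ be the Dirac mass at $x$ with value $\nu$.

Let $\Pi$ be the spectral projection of $L_0$ onto $(-\infty,-\mu+\kappa]$. By (ii), both $(1-\Pi)\varphi_m$ and $L_0(1-\Pi)\varphi_m$ tend to zero in $L^2$. Thus $(1-\Pi)\varphi_m\to0$ in $H^2$, and hence uniformly. It follows that $\|\Pi\delta_\nu\|\ge c$. By the spectral theorem,
\begin{equation}\label{positive}
\langle e^{-sL_0}\delta_\nu,\delta_\nu\rangle\ge c\,e^{(\mu-\kappa)s},\qquad s>0 .
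\end{equation}

On $[-1,S]$, the coefficients of the first-order operator $L_t-L_0$ are $O(d\sqrt S)$, by \eqref{drift}. The parallel transport in time moves unit vectors of $\R^{\bar n}$ by $O(d\sqrt S)$ as well. We use Duhamel's formula, with (iii) and the short-time heat kernel bounds on the first unit of time. It gives
\[
\|W_i(t)+\eps e^{-(t-s_i)L_0}\delta_\nu\|\le C\eps\,d\sqrt S\,e^{(\mu+\kappa)(t-s_i)},\qquad s_i+1\le t\le S .
\]
Pair this with $e^{-L_0}\delta_\nu$, which is bounded in $L^2$. Since $d\sqrt S\,e^{2\kappa S}=d^{0.92}\sqrt S\to0$, inequality \eqref{positive} shows that
\[
-\langle W_i(t),e^{-L_0}\delta_\nu\rangle\ge c\,\eps\,e^{(\mu-\kappa)(t-s_i)} .
\]
All these terms have the same sign, and $s_1=0$. Therefore
\[
c\,\eps\,e^{(\mu-\kappa)t}\le\|V(t)\|\le C\eps I\,e^{(\mu+\kappa)t},\qquad1\le t\le S .
\]

On $[S/2,S]$ we get $\|V\|/(\eps I)\ge c\,d^{-1.98}/I\to\infty$. By \eqref{Wi}, the jumps of $V$ on this interval change $\log\|V\|$ by $o(1)$ in total. Between the jumps, $(\log\|V\|)'=-\mathcal Q_t(V)$. Since $I\le e^{\mu S/4}$, we also have $\|V(S)\|\ge c\,e^{0.235\mu S}\|V(S/2)\|$. As $0.235>1/6$, the quotient is at most $-\mu/3$ at some $t_0\in[S/2,S]$.
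\end{proof}

\subsection{The nonlinear phase}

\begin{proof}[Proof of Proposition \ref{prop:drop}]
Write $v=\exp_uW$, with the exponential map of $h$. In $v_t-\tau_h(v)$, the second derivatives of $u$ appear only through $u_t-\tau_h(u)=0$. Those of $W$ appear only through $\partial_tW+\nabla^*\nabla W$, multiplied by the invertible differential of $\exp_u$. Also, $\tau_{h+\eps b}-\tau_h$ is a function of the $1$-jet, with $C^1$ norm $O(\eps K)$. Hence, as long as $t\le\ell$ and $\|W\|_{C^1}\le1/C_*$,
\begin{equation}\label{eqW}
(\partial_t+L_t)W=F+Z,\qquad|Z|\le C_*\big(|W|+|\nabla W|+\eps K\big)\big(|W|+|\nabla W|\big).
\end{equation}
Regarding this as a linear heat system with bounded lower-order coefficients, we get
\begin{equation}\label{smooth}
\|W(t)\|_{C^1\cap H^1}\le C_*\sup_{[t-1,t]}\|W\|+C\eps K .
\end{equation}
Let $\delta>0$ be small, depending only on $\mathcal V$ and $\mu_0$. By \eqref{smooth}, the solution $v$ stays smooth and \eqref{eqW} stays valid as long as $\|W\|\le2\delta$ and $t\le\ell$.

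On $[-1,t_0]$, Gronwall's inequality gives $\|W\|_{C^1\cap H^1}\le\eps K^C$. Hence $\|Z\|\le\eps^2K^C$ there. By \eqref{eps}, it follows that $\|W-\sum_iW_i\|_{H^1}=o(\eps)$ on this interval. Set
\[
\widetilde W(t)=W(t)-\sum_{s_i+1>t}W_i(t),\qquad y=\|\widetilde W\|,\qquad\mathcal Q=\mathcal Q_t(\widetilde W).
\]
By \eqref{Wi}, $\|W-\widetilde W\|\le\eps^{3/4}$. Moreover $(\partial_t+L_t)\widetilde W=Z$, except for jumps of total $H^1$ size $O(\eps I)$. Lemma \ref{lem:linear} gives
\[
y\le\eps^{3/4}\text{ on }[-1,t_0],\qquad y(t_0)/(\eps I)\to\infty,\qquad\mathcal Q(t_0)\le-\mu_0/3+o(1).
\]

Let $t_1$ be the first time after $t_0$ at which one of the following occurs:
\[
\text{(a) } y\ge\delta,\qquad\text{(b) } y(t)\le\tfrac12\sup_{[t_0,t]}y,\qquad\text{(c) }\mathcal Q\ge-\mu_0/4,\qquad\text{(d) } t=\ell .
\]
On $[t_0,t_1]$, the jumps change $\log y$ and $\mathcal Q$ by $o(1)$ in total. On $[t_0,t_1)$ we have $y\ge\eps$, so \eqref{eqW} and \eqref{smooth} give
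\[
\|Z\|\le C_*(y+\eps^{3/4})^2\le C_*\,y\,(y+\eps^{1/2}).
\]
Between the jumps, and for small $\delta$, we therefore have
\[
\frac{y'}{y}\ge-\mathcal Q-\frac{\|Z\|}{y}\ge\frac{\mu_0}8
\]
and
\begin{align*}
\mathcal Q'&=\frac{-2\|(L_t-\mathcal Q)\widetilde W\|^2+2\langle(L_t-\mathcal Q)\widetilde W,Z\rangle+\langle(\partial_tL_t)\widetilde W,\widetilde W\rangle}{y^2}\\
&\le\frac{\|Z\|^2}{2y^2}+Ce(t)\le C_*(y^2+\eps)+Ce(t).
\end{align*}

The first inequality excludes (b). It also gives $t_1\le t_0+C\log(1/\eps)=o(\ell)$, which excludes (d), and $\int_{t_0}^{t_1}y^2\le C_*\delta^2$. The second inequality and \eqref{drift} then yield
\[
\mathcal Q(t_1)\le-\frac{\mu_0}3+C_*\delta^2+C\big(\eps\ell+\sqrt{\ell D}\big)+o(1)<-\frac{\mu_0}4
\]
for small $\delta$ and large $m$. This excludes (c). So (a) occurs, and
\[
\|W(t_1)\|=\delta+o(1),\qquad\|W(t_1-1)\|\le e^{-\mu_0/8}\delta+o(1).
\]

Finally, $|W|=\operatorname{dist}_h(u,v)$, and $u$ moves by $o(1)$ in $L^2$ during $[t_1-1,t_1]$. By the triangle inequality,
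\[
\int_{t_1-1}^{t_1}\|v_t\|\,dt\ge(1-e^{-\mu_0/8})\,\delta-o(1).
\]
The Cauchy--Schwarz inequality and the energy identity for $v$ prove the proposition, with $\eta=\frac12(1-e^{-\mu_0/8})^2\delta^2$.
\end{proof}

\end{document}
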